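\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\res}{\mathbin{\llcorner}}

\title[Semmes manifolds and Lipschitz retracts]{Semmes manifolds with a quadratic isoperimetric inequality are absolute Lipschitz neighborhood retracts}
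\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30L99, 49Q15, 54C20, 42B35}
\keywords{Ahlfors regular space, isoperimetric inequality, Lipschitz extension, metric manifold, strong $A_\infty$--weight}

\begin{document}

\begin{abstract}
We prove that a closed, Ahlfors $n$--regular, linearly locally contractible metric $n$--manifold, oriented and smoothable, is an absolute Lipschitz neighborhood retract if and only if its short loops satisfy a quadratic isoperimetric inequality. Thus there is no obstruction to Lipschitz extension beyond dimension two. The criterion holds for every deformation of a closed oriented Riemannian manifold by a strong $A_\infty$--weight.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines when an Ahlfors regular manifold with controlled topology behaves like a smooth one as a target of Lipschitz mappings. By a \emph{Semmes manifold} we mean an Ahlfors $n$--regular, linearly locally contractible metric space homeomorphic to a closed oriented smooth $n$--manifold. We show that a Semmes manifold is an absolute Lipschitz neighborhood retract exactly when its short loops bound discs of quadratic area. A condition on curves alone therefore makes it possible to extend Lipschitz mappings from subsets of arbitrary metric spaces. It also yields a Lipschitz parametrization of degree one by the underlying smooth manifold. The condition cannot be omitted.

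These spaces grew out of the work of David and Semmes \cite{DS90,Se93} on strong $A_\infty$--weights and the quasiconformal Jacobian problem. The hope was that a geometry with Euclidean volume growth and Euclidean Sobolev inequalities should have a bi--Lipschitz parametrization. Semmes \cite{Se96c}, Laakso \cite{La} and Bishop \cite{Bi} showed that this fails, and for general Semmes manifolds even quasisymmetric parametrizations may be missing \cite{Se96b,PW}. Much of the Euclidean theory nevertheless survives. Semmes manifolds support a Poincar\'e inequality \cite{Se96a}, which is the hypothesis under which Korte and Maasalo \cite{KM} prove that strong $A_\infty$--weights are Muckenhoupt weights. They are uniformly rectifiable by G.~C.~David \cite{Da}, and they carry a fundamental integral current by Basso, Marti and Wenger \cite{BMW}. None of these results produces a nondegenerate Lipschitz mapping of a whole cube into the space.

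In the general theory, Lang and Schlichenmaier \cite{LS} reduce Lipschitz extension to Lipschitz connectedness in all dimensions. Basso, Wenger and Young \cite{BWY} deduce isoperimetric inequalities from Lipschitz connectedness. In the opposite direction, Lytchak, Wenger and Young \cite{LWY} obtain Sobolev and H\"older discs from a quadratic isoperimetric inequality. Our main result is the passage from loops to spheres of every dimension.

The proof fills a sphere approximately by slices of the fundamental current. Where such a slice is flat, it has multiplicity one. This allows us to parametrize a fixed portion of it with arbitrarily little waste, and then to iterate. What remains is a collection of holes of small total volume. In the last section we show how to remove such holes, compare five conditions on a Semmes manifold, and return to strong $A_\infty$--weights.

\section{Preliminaries}

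\subsection{Assumptions on the space}
Throughout, $(X,d)$ is homeomorphic to a closed, connected, oriented smooth manifold $M$ of dimension $n\geq2$. We assume that $\mu=\mathcal H^n$ satisfies
\[
r^n/C\leq\mu(B(x,r))\leq Cr^n,\qquad 0<r\leq\diam X,
\]
and that every ball $B(x,r)$ with $r<1/C$ is contractible in $B(x,Cr)$. Then $X$ is doubling, and it is quasiconvex by \cite{Se96a}. We regard $X$ as a subset of $\ell^\infty$.

Constants $C$ may depend on $X$ and on the dimensions. Other dependencies are displayed. A scale is \emph{small} if it is below a threshold depending only on $X$ and on the numerical parameters of the statement.

Linear local contractibility has two standard consequences. A mapping from the vertices of a complex of bounded dimension into $X$, with small oscillation on simplices, extends continuously with the oscillation on each simplex multiplied by at most $C$. Also, two mappings from a compact subset of $X$ into $X$ at a small distance $t$ are homotopic with tracks of diameter at most $Ct$.

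Let $G\subset X$ be compact with $\diam G\leq 2r$, and let $0<\eta<1<\Lambda$. Write $W_l$ for the set of points within distance $\Lambda l$ of some $x'$ with $\eta l\leq\dist(x',G)\leq\Lambda l$. By regularity, $\mu(W_l)$ is at most $C(\eta,\Lambda)$ times the measure of $\{\eta l/2\leq\dist(\cdot,G)\leq2\Lambda l\}$. These sets have bounded overlap for dyadic $l$, and hence
\begin{equation}\label{eq:carleson}
\sum_{l=2^{-j}r,\ j\geq0}\mu(W_l)\leq C(\eta,\Lambda)r^n.
\end{equation}

\subsection{Currents and slices}
We use the currents of Ambrosio and Kirchheim \cite{AK}. Let $\Fill(Z)$ be the infimum of the masses $\M(S)$ of integer rectifiable currents $S$ \emph{in $\ell^\infty$} with $\partial S=Z$. If $Z$ is a compactly supported integral $k$--cycle and $\varphi$ is a Lipschitz mapping into $\ell^\infty$, the affine homotopy gives
\begin{equation}\label{eq:homotopy}
\Fill(Z-\varphi_\#Z)\leq C(1+\Lip\varphi)^k\int\|x-\varphi(x)\|\,d\|Z\|(x).
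\end{equation}

By \cite[Theorem 1.1]{BMW}, the $n$th homology of integral currents in $X$ is generated by a cycle $\cur X$ with $\mu/C\leq\|\cur X\|\leq C\mu$, and $\varphi_\#\cur X=\deg(\varphi)\cur M$ for Lipschitz $\varphi:X\to M$. Consequently, if $\varphi$ is a Lipschitz mapping of $X$ into a compact polyhedron, then $\varphi_\#\cur X$ represents the image of the fundamental class $[X]$. Indeed, $\varphi$ is homotopic, and hence Lipschitz homotopic, to a Lipschitz mapping that factors through a degree one mapping onto $M$.

For a Lipschitz mapping $\pi$ into $\R^q$, the slices $\langle S,\pi,y\rangle$ commute with restriction and, up to sign, with the boundary. Moreover,
\[
\int_{\R^q}\|\langle S,\pi,y\rangle\|\,dy\leq(\Lip\pi)^q\|S\|.
\]
Suppose that we slice $\cur X$ by some of the equations $u_i=t_i$, where $u_1,\dots,u_k$ are Lipschitz, and restrict by inequalities $u_j<t_j$ or $u_j>t_j$ in the other functions. For almost every $t\in\R^k$, the boundary is given by the Leibniz rule. To see this, integrate in $t$ against an arbitrary product of smooth probability densities. The identity then becomes the Leibniz rule for Lipschitz functions.

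\subsection{Lipschitz connectedness and perforations}
Cubes have sides parallel to the axes, and $l(Q)$ is the side length. A \emph{sphere} is a Lipschitz mapping $f:\partial Q\to X$, where $Q\subset\R^m$ is a cube. We identify spheres that differ by a homothety of the domain, and write
\[
|f|=l(Q)\Lip f,\qquad \cur f=f_\#\partial\cur Q.
\]
The space $X$ is \emph{locally Lipschitz $k$--connected} if, for $m\leq k+1$, every sphere with $|f|$ small has a $C\Lip f$--Lipschitz extension to $Q$. It is an \emph{absolute Lipschitz neighborhood retract} if it is a Lipschitz retract of a neighborhood in $\ell^\infty$. Equivalently, every $\lambda$--Lipschitz mapping from a subset of any metric space into $X$ has a $C\lambda$--Lipschitz extension to the $(C\lambda)^{-1}$--neighborhood of that subset.

\begin{definition}
A \emph{perforation} of $f$ is a Lipschitz extension $F$ of $f$ to $Q\setminus\bigcup_i\inte Q_i$, with values in $X$, where the $Q_i$ are countably many subcubes with disjoint interiors. Its \emph{holes} are the spheres $f_i=F|_{\partial Q_i}$. We set
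\[
|F|=l(Q)\Lip F,\qquad w(F)=\sum_i\Fill\cur{f_i}.
\]
\end{definition}

Clearly $\sum_i|f_i|^m\leq|F|^m$. If we insert a $\lambda$--Lipschitz perforation into each hole, the result is $\max\{\lambda,\Lip F\}$--Lipschitz, as is seen by following segments. By adding collars, we may move each hole to a dyadic cube of comparable size in the interior of $Q_i$. This multiplies $|F|$ by a dimensional constant and does not change the spheres $f_i$.

\begin{lemma}\label{lem:sum}
Let $m\geq3$. Suppose that $|f|,|f_1|,\dots,|f_k|\leq\rho$ and that the images of these spheres lie in a set of diameter $\rho$. Then $f$ has a perforation with $|F|\leq C(k)\rho$ whose holes are $f_1,\dots,f_k$ and one more sphere $f_0$. Their cubes have sides at least $l(Q)/C(k)$, and $\cur{f_0}=\cur f-\sum_{i\geq1}\cur{f_i}$.
\end{lemma}

\begin{proof}
Place $Q_1,\dots,Q_k$ in a row inside $Q$. Join consecutive cubes, and $Q_1$ and $\partial Q$, by segments. Let $Y$ be the union of the segments and the boundaries of all these cubes. By quasiconvexity the given spheres extend to $Y$. The rest of $Q\setminus\bigcup_iQ_i$ is an open cell. After a cube $Q_0$ is removed from it, there is a piecewise linear retraction onto $Y$, and we compose with this retraction. Since $\dim Y<m$, the perforated cube is pushed to the zero current, which gives the last claim.
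\end{proof}

The next lemma turns filling volume into holes. The use of the Hurewicz theorem goes back to White \cite{Wh}, and the deformation onto a Whitney complex follows \cite{Yo,BWY}.

\begin{lemma}\label{lem:hurewicz}
Let $m\geq3$ and let $X$ be locally Lipschitz $(m-2)$--connected. For every $\eps>0$ there is $L$ such that each sphere with $|f|\leq r$, $r$ small, has a perforation with $|F|\leq Lr$ and
\[
\sum_i|f_i|^m\leq C\Fill\cur f+\eps r^m.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=l(Q)=1$, and let $0<\delta<1/2$. Choose $S$ with $\partial S=\cur f$ and $\M(S)\leq\Fill\cur f+\delta\leq C$. We may assume that $S$ lies in a ball $B\subset\ell^\infty$ of radius $\sqrt m$ centered on the image of $f$. Put $\rho(x)=\delta+\dist(x,X)$. For $j\geq0$ and $z$ in a maximal $2^j\delta$--separated subset of $X$, let
\begin{equation}\label{eq:bumps}
\phi_{j,z}(x)=\big(\min\{\rho(x)-2^{j-1}\delta,\ 2^{j+2}\delta-\rho(x),\ 2^{j+3}\delta-\|x-z\|\}\big)_+.
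\end{equation}
The sum of these functions is comparable to $\rho$. Dividing by it, we obtain a mapping $\kappa$ of $B$ into the nerve $P$ of the sets $B\cap\{\phi_{j,z}>0\}$, with local Lipschitz constant at most $C/\rho$. By doubling, $P$ has at most $C(\delta)$ vertices, each of degree at most $C$. For a simplex $\sigma$ of $P$, let $\rho_\sigma$ be the least value of $2^j\delta$ at its vertices.

Let $\Delta$ be the $(m-1)$--skeleton of the full simplex on the vertices of $P$. Extend $(j,z)\mapsto z$, simplex by simplex, to $\psi:\Delta\to X$. On each simplex, $\Lip\psi$ is at most $C$ times the diameter of the images of its vertices.

Triangulate $\partial Q$ regularly with mesh $\delta/C$, and let $g$ be a simplicial approximation of $\kappa\circ f$. The linear homotopy between them has mass at most $C\delta^{1-m}$ and stays where $\rho_\sigma\leq C\delta$. Add it to $\kappa_\#S$ and apply the Federer--Fleming deformation \cite{FF} in each simplex of $P$. We obtain an integer chain $\sum a_\sigma\sigma$ with boundary $g_\#\partial\cur Q$. Each $|a_\sigma|$ is at most $C$ times the mass that was in the simplices containing $\sigma$. Hence
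\[
\sum_\sigma|a_\sigma|\rho_\sigma^m\leq C\M(S)+C\delta.
\]

The complex $\Delta$ is $(m-2)$--connected and $m-1\geq2$. By the Hurewicz theorem, $g$ has a piecewise linear perforation with values in $\Delta$ whose holes are $|a_\sigma|$ standard copies of $\pm\partial\sigma$ for each $\sigma$. For fixed $\delta$ there are only finitely many combinatorial possibilities, so its Lipschitz constant can be taken to be at most $C(\delta)$. After composition with $\psi$, these holes have sizes at most $C\rho_\sigma$.

Finally, join $f$ to $\psi\circ g$ across a collar of width $\delta$. Divide the collar into at most $C\delta^{1-m}$ prisms over the triangulation and extend to the boundaries of the prisms. Radial projection turns each prism into a hole of size at most $C\delta$. These holes contribute at most $C\delta$ to the sum, and it remains to choose $\delta$ small.
\end{proof}

\subsection{Strong $A_\infty$--weights}
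Give $M$ a Riemannian distance $|x-y|$. A weight $\omega$ is a \emph{strong $A_\infty$--weight} if $d\nu=\omega\,d\mathrm{vol}$ is doubling and $\nu(B(x,|x-y|))^{1/n}$ is comparable to a distance $d$. The \emph{deformation} $X=(M,d)$ is Ahlfors $n$--regular and quasisymmetric to $M$, so it is a Semmes manifold. The weight satisfies a reverse H\"older inequality; see \cite{DS90,Se93,KM}, or \cite[Theorem 7.11]{HK} for compact spaces.

We write $u\in W^{1,p}(Q,X)$ if the functions $d(u(\cdot),x)$, $x\in X$, are in $W^{1,p}(Q)$ and their gradients have a common majorant $g\in L^p(Q)$. We call $g$ a \emph{gradient bound} for $u$.

\begin{theorem}\label{thm:weights}
Let $X$ be a deformation by a strong $A_\infty$--weight and let $Q$ be the unit square. There is $p>2$ such that every $f:\partial Q\to X$ with $\Lip f$ small has a continuous extension $u\in W^{1,p}(Q,X)$ with a gradient bound satisfying $\|g\|_p\leq C\Lip f$.
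\end{theorem}

\begin{proof}
We work in a chart of $M$ and write $\lambda=\Lip f>0$. For each Whitney square $W$ of $\inte Q$, let $y_W$ be the value of $f$ at a nearest boundary point. Define $s_W$ by $\nu(B(y_W,s_W))=(\lambda l(W))^n$. For neighboring squares, doubling and reverse doubling give $s_{W'}\leq Cs_W$ and $|y_W-y_{W'}|\leq Cs_W$. With a Whitney partition of unity $\zeta_W$, put
\[
u=\sum_W\zeta_W\,(y_W+s_Wz_W),
\]
where the $z_W$ are independent and uniformly distributed in the unit ball. Then $u(W)\subset B_W=B(y_W,Cs_W)$, so $u$ extends $f$ continuously. For $x\in W$ we have $|Du(x)|\leq Cs_W/l(W)$, and the distribution of $u(x)$ has density at most $Cs_W^{-n}$.

Let $\sigma_W^n$ be the maximal function of $\omega\chi_{5B_W}$. Then $d(a,b)\leq C\sigma_W(a)|a-b|$ on $B_W$. By the reverse H\"older inequality, the $L^p$--mean of $\sigma_W$ over $B_W$ is at most $C\lambda l(W)/s_W$ for some $p>n$. Thus $g=C\sigma_W(u)s_W/l(W)$ is a gradient bound on $W$, and $\Ex\int_Wg^p\leq C\lambda^p|W|$. Summing over $W$, we find a suitable choice of the $z_W$.
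\end{proof}

\section{Main result}

We shall need the following consequence of the results of G.~C.~David \cite{Da}.

\begin{theorem}\label{thm:david}
For every $K$ there is $K'$ with the following property. If $B\subset X$ is a ball of small radius $r$, and $\Phi:X\to\R^n$ is $K$--Lipschitz with $|\Phi(B)|\geq r^n/K$, then $\Phi$ is $K'$--bi--Lipschitz on a compact set $G\subset B$ with $\mu(G)\geq r^n/K'$. Moreover, every small ball admits such a mapping with $K$ depending only on $X$.
\end{theorem}

This is our main theorem.

\begin{theorem}\label{thm:main}
If $X$ is locally Lipschitz $1$--connected, then it is locally Lipschitz $k$--connected for every $k$, and it is an absolute Lipschitz neighborhood retract.
\end{theorem}

The proof is an induction based on the following property of spheres on $m$--cubes.
\begin{itemize}
\item[$(P_m)$] For every $\eps>0$ there is $L$ such that each sphere with $|f|$ small has a perforation with $|F|\leq L|f|$ and $\sum_i|f_i|^m\leq\eps|f|^m$.
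\end{itemize}
By Theorem~\ref{thm:holes} in the next section, $(P_m)$ implies that small spheres extend to the whole cube. In the four lemmas below, $3\leq m\leq n$ and $q=n-m$. The letter $\pi$ denotes an arbitrary $n$--Lipschitz mapping $X\to\R^q$, and no constant depends on $\pi$. When $q=0$, slicing and integration over $\R^q$ are trivial operations.

The first lemma is the source of multiplicity one.

\begin{lemma}\label{lem:degree}
For every $K\geq1$ there is $\eta>0$ with the following property. Let $B=B(x,r)$ be small, and let $\Phi:X\to\R^n$ be $K$--Lipschitz with
\[
d(u,v)\leq K|\Phi(u)-\Phi(v)|+\eta r\qquad\text{for }u,v\in\overline B.
\]
Then $V=B(\Phi(x),r/(2K))$ lies in $\Phi(B)$, and
\[
\Phi_\#\big(\cur X\res(B\cap\Phi^{-1}V)\big)=\pm\cur V.
\]
\end{lemma}

\begin{proof}
If $\eta\leq1/2$, then $\Phi(\partial B)$ misses $V$. Thus $\Phi|_B$ has a constant degree $a$ over $V$. Collapsing $\R^n\setminus V$ to a point gives a Lipschitz mapping $X\to S^n$ of degree $a$, so the current in question is $a\cur V$.

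Let $U$ be the $\eta r/K$--neighborhood of $\Phi(\overline B)$, triangulated with mesh at most $\eta r/K$. Send each vertex to a point of $\overline B$ whose image is within $\eta r/K$ of it, and extend to a continuous $g:U\to X$. Then $d(g\Phi(u),u)\leq C\eta r$ on $\overline B$ and $|\Phi g(z)-z|\leq CK\eta r$ on $U$. For small $\eta$, the first estimate shows that $g\Phi|_B$ has degree one at $x$, and the second that $g^{-1}(x)\subset V$. By the multiplication formula for degrees, $a$ divides $1$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
For every $0<\tau<1$ there is $K$ such that, for every $\pi$ and every ball $B$ of small radius $r$, one of the following holds.
\begin{itemize}
\item[(i)] There are a ball $\overline B(x,2l)\subset B$ with $l\geq r/K$ and a unit vector $e\in\R^q$ such that $e\cdot\pi$ oscillates by at most $\tau l$ on this ball.
\item[(ii)] There is a $K$--Lipschitz mapping $\Phi=(\pi,p):X\to\R^q\times\R^m$ which is $K$--bi--Lipschitz on a compact set $G\subset B$ with $\mu(G)\geq r^n/K$.
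\end{itemize}
\end{lemma}

\begin{proof}
Theorem~\ref{thm:david} gives a $K_0$--Lipschitz $\Psi:X\to\R^n$ that is $K_0$--bi--Lipschitz on a compact set $G_0\subset\frac12B$ with $\mu(G_0)\geq r^n/K_0$. Extend $\pi\circ(\Psi|_{G_0})^{-1}$ to a Lipschitz mapping $\tilde\pi$ on $\R^n$, and let $\eta>0$. The locations and scales at which a Lipschitz mapping is not close to an affine one form a Carleson set; see \cite{DS93}. Together with \eqref{eq:carleson}, this gives $x\in G_0$ and $r/C(\eta)\leq l\leq r/8$ with two properties: $\dist(\cdot,G_0)\leq\eta l$ on $B'=\overline B(x,2l)$, and $\tilde\pi$ is within $\eta l$ of an affine mapping $z\mapsto Az+b$ on $B(\Psi(x),3K_0l)$. Hence $|\pi-A\Psi-b|\leq C\eta l$ on $B'$.

If $|A^Te|\leq\tau/(8K_0)$ for a unit vector $e$, then (i) holds for small $\eta$. Otherwise let $p$ be $\Psi$ followed by the orthogonal projection onto $\ker A\cong\R^m$. Then
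\[
d(u,v)\leq C(\tau)\big(|\Phi(u)-\Phi(v)|+\eta l\big)\qquad\text{on }B'.
\]
If $\eta$ is small in terms of $\tau$, Lemma~\ref{lem:degree} shows that $\Phi(B)$ contains a ball of radius $l/C(\tau)$. Now (ii) follows from Theorem~\ref{thm:david}.
\end{proof}

Next we measure how much of the slices $T_y=\langle\cur X,\pi,y\rangle$ cannot be parametrized. For a nonempty Borel set $A\subset X$, let
\[
v_y(A,\rho)=\inf\big\{\Fill\big(\cur f-\partial(T_y\res A)\big)+w(F)\big\}.
\]
The infimum is over all spheres $f$ and their perforations $F$ such that $|F|\leq\rho$ and the image of $F$ is within distance $\rho$ of $A$. Define, as an upper integral,
\[
\N(A,\rho)=\int_{\R^q}^*v_y(A,\rho)\,dy,\qquad\N(\emptyset,\rho)=0.
\]
A constant $F$ shows that $\N(A,\rho)\leq C\mu(A)$. If $A_1,\dots,A_k$ are disjoint and their union has diameter at most $\rho$, then
\begin{equation}\label{eq:subadd}
\N\Big(\bigcup_iA_i,\,C(k)\rho\Big)\leq\sum_i\N(A_i,\rho).
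\end{equation}
Indeed, given competitors $f_i$ and $F_i$, apply Lemma~\ref{lem:sum} to a constant sphere and the reflections of the $f_i$. This gives a sphere $f$ with $\cur f=\sum\cur{f_i}$. A second application perforates $f$ with the holes $f_i$ and one hole whose current is zero, and we insert the $F_i$.

Let $\partial_tA$ be the set of $x$ for which $B(x,t)$ meets both $A$ and $X\setminus A$. The following lemma is the main step.

\begin{lemma}\label{lem:slices}
Let $X$ be locally Lipschitz $(m-2)$--connected. For every $\theta>0$ there is $C_\theta$ with the following property. For every $0<s<1$ there is $L$ such that
\[
\N(A,Lr)\leq\theta\mu(A)+C_\theta\,\mu(\partial_{sr}A)+sr^n
\]
for all $\pi$, all small $r$ and all Borel sets $A$ with $\diam A\leq r$.
\end{lemma}

\begin{proof}
Call $\theta$ \emph{admissible} if the statement holds for it. Large numbers are admissible. Fix $\theta_0>0$. It suffices to find $c'>0$, depending only on $\theta_0$ and $X$, such that $\theta-c'$ is admissible whenever $\theta\geq\theta_0$ is. Fix such a $\theta$.

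We claim that there is $c=c(\theta_0)>0$ with the following property. For every $\eps>0$ there are $s\in(0,1)$ and $L$ such that each ball $B$ of small radius $r$ admits a Borel set $D\subset2B$ with
\begin{equation}\label{eq:claim}
\N(D,Lr)\leq\theta\mu(D)-cr^n\qquad\text{and}\qquad\mu(\partial_{sr}D)\leq\eps r^n.
\end{equation}

Assume this for the moment, and let $A$, $r$ and $s$ be as in the lemma. Take a maximal $sr/2$--separated set in $A\setminus\partial_{sr}A$, and let $B_i$ be the balls of radius $sr/8$ around its points. There are at most $Cs^{-n}$ of them, and the balls $2B_i$ are disjoint and lie in $A$. Choose $D_i\subset2B_i$ as in \eqref{eq:claim}, with parameters $\eps$ and $s_1$. Apply admissibility to $A\setminus\bigcup D_i$ with the parameter $s_1s/8$. By \eqref{eq:subadd}, for a suitable $L$,
\[
\N(A,Lr)\leq\theta\mu(A)-c'\mu(A\setminus\partial_{sr}A)+C_\theta\mu(\partial_{sr}A)+(CC_\theta\eps+s/8)r^n,
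\]
where $c'=\min\{c/C,\theta_0/2\}$. Taking $\eps$ small shows that $\theta-c'$ is admissible.

To prove the claim, we apply Lemma~\ref{lem:dichotomy} with $\tau$ small in terms of $\theta_0$. Suppose first that (i) holds. After a rotation, $e\cdot\pi=\pi_1$. Let $s\leq1/K$. By averaging over $t\in(l,2l)$, we find $D=B(x,t)$ such that $Z=\partial(\cur X\res D)$ has mass at most $Cl^{n-1}$ and $\mu(\partial_{sr}D)\leq Csr^n$. For almost every $y$, the cycle $\partial(T_y\res D)=\pm\langle Z,\pi,y\rangle$ is, up to sign, the boundary of
\[
\langle Z,(\pi_2,\dots,\pi_q),(y_2,\dots,y_q)\rangle\res\{\pi_1<y_1\}.
\]
It vanishes unless $y_1$ lies in an interval of length $\tau l$. Therefore $\N(D,r)\leq C\tau l^n\leq\theta_0\mu(D)/2$, and \eqref{eq:claim} follows since $\mu(D)\geq(r/K)^n/C$.

Now suppose that (ii) holds, and write $E=\Phi(G)$. We proceed in four steps.

\emph{Step 1. Cells.} Put $\Lambda=20nK^2$, and let $\eta>0$ be small. Consider the half--open dyadic cubes of $\R^n$ with sides $2^{-j}r$, $j\geq0$, all translated by a vector $\xi$ that is uniformly distributed in $[0,r)^n$. A cube $R$ is \emph{good} if there is $x\in G\cap\Phi^{-1}(R)$ such that
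\[
\dist(\cdot,G)\leq\eta\,l(R)\quad\text{on the closure of }B_R=B(x,\Lambda l(R)).
\]
On that closure, $d(u,v)\leq K|\Phi(u)-\Phi(v)|+4K^2\eta\,l(R)$. Thus Lemma~\ref{lem:degree} applies, with $V\supset3R$. In particular, every point of $R$ is within $K\eta\,l(R)$ of $E$, so all children of $R$ meet $E$.

Let $\mathcal C$ be the family of children of good cubes. For $R\in\mathcal C$ put
\[
D(R)=\{u\in\Phi^{-1}(R):\dist(u,G)\leq l(R)\}.
\]
Disjoint cubes give disjoint sets, and nested cubes give nested sets. Since $\Phi$ is bi--Lipschitz on $G$, the set $D(R)$ is within distance $\Lambda l(R)/2$ of any point of $G\cap\Phi^{-1}(R)$. If $\hat R$ is the parent of $R$, then likewise $D(R)\subset\frac12B_{\hat R}$, and so $D(R)=B_{\hat R}\cap\Phi^{-1}(R)$. It follows that $\dist(\cdot,G)\leq2\eta\,l(R)$ on $D(R)$ and that
\begin{equation}\label{eq:one}
\Phi_\#(\cur X\res D(R))=\pm\cur R.
\end{equation}
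If $R\in\mathcal C$ is good and $R'$ is a child of $R$, then $D(R')=D(R)\cap\Phi^{-1}(R')$, so the signs for $R$ and $R'$ agree. Also, $\Phi$ maps $\partial_tD(R)$ into the $Kt$--neighborhood of $\partial R$ when $t\leq l(R)$.

\emph{Step 2. The cost of all cuts.} For $R\in\mathcal C$ let
\[
e(R)=\int\dist(u,G)\,d\|\partial(\cur X\res D(R))\|(u).
\]
For almost every $\xi$, this boundary consists of parts of the slices of $\cur X$ by the coordinates of $\Phi$ at the faces of $R$. The slicing inequality gives
\begin{equation}\label{eq:cuts}
\Ex\sum_{R\in\mathcal C}e(R)\leq C(K)\sum_{l=2^{-j}r}\int_{\{\dist(\cdot,G)\leq2\eta l\}}\frac{\dist(u,G)}{l}\,d\mu(u)\leq C(K)\eta r^n.
\end{equation}
The last inequality holds because, for each $u$, the series is geometric with largest term at most $2\eta$. Thus the total cost is small however many cuts we make.

\emph{Step 3. Parametrization along good cubes.} Let $y\in\R^q$ have no coordinate on the grid, and write $R_y=\overline R\cap(\{y\}\times\R^m)$. Consider the dyadic Whitney cubes $W$ of $\R^n\setminus E$, chosen with $\dist(W,E)\geq2\diam W$, that lie within distance $\sqrt n\,r$ of $E$. By local Lipschitz $(m-2)$--connectedness, the Whitney construction extends $(\Phi|_G)^{-1}$, face by face, to a $C(K)$--Lipschitz mapping of $E\cup\bigcup_W\partial W_y$ into $X$. Extend it further to a $C(K)$--Lipschitz mapping $\Gamma_y:\R^n\to\ell^\infty$. Then
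\[
\|u-\Gamma_y\Phi(u)\|\leq C(K)\dist(u,G)\qquad\text{for }u\in X.
\]

If $R\in\mathcal C$, the Whitney cubes meeting $\overline R$ are smaller than $R$. Hence $f_{R,y}=\Gamma_y|_{\partial R_y}$ takes its values in $X$. By \eqref{eq:one}, the mapping $\Gamma_y\Phi$ pushes $\partial(T_y\res D(R))$ to $\pm\cur{f_{R,y}}$. We orient $R_y$ so that the sign is positive. If $R_y$ is empty, both currents are zero. By \eqref{eq:homotopy} and the slicing inequality,
\begin{equation}\label{eq:cut}
\int^*\Fill\big(\cur{f_{R,y}}-\partial(T_y\res D(R))\big)\,dy\leq C(K)e(R).
\end{equation}

For $R\in\mathcal C$, let $\mathcal S(R)\subset\mathcal C$ consist of the maximal dyadic subcubes of $R$ that are not good. We allow $\mathcal S(R)=\{R\}$. These cubes have the same sign in \eqref{eq:one} as $R$, and every point of $R$ outside them belongs to $E$. Thus $\Gamma_y$ restricts to a perforation of $f_{R,y}$, with values in $X$, whose holes are the $f_{R',y}$ with $R'\in\mathcal S(R)$.

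Using Lemma~\ref{lem:sum} with $k=1$, insert into each hole an almost optimal competitor $(f',F')$ for $v_y(D(R'),Ll(R'))$. The additional hole has current $\cur{f_{R',y}}-\cur{f'}$. Therefore \eqref{eq:cut} yields, for every $L\geq1$,
\begin{equation}\label{eq:tree}
\begin{split}
\N\big(D(R),C(K)Ll(R)\big)\leq{}&C(K)e(R)\\
&+\sum_{R'\in\mathcal S(R)}\Big(\N\big(D(R'),Ll(R')\big)+C(K)e(R')\Big).
\end{split}
\end{equation}

\emph{Step 4. Iteration.} Let $W_l$ be the sets in \eqref{eq:carleson} for $G$, $\eta$ and $2\Lambda$. They do not depend on $\xi$. If a cube $R$ of side $l$ meets $E$ and is not good, then $G\cap\Phi^{-1}(R)\subset W_l$. If moreover $R\in\mathcal C$, then $W_l$ contains the $l$--neighborhood of $D(R)$. By \eqref{eq:carleson} there are $k=k(K,\eta)$ and $G'\subset G$ with $\mu(G')\geq\mu(G)/2$ such that each point of $\Phi(G')$ lies in at most $k$ cubes that are not good.

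Let $\mathcal R_1$ consist of the maximal cubes of $\mathcal C$ with side at least $2^{-k-1}r$, and put $D=\bigcup_{R\in\mathcal R_1}D(R)\subset2B$. Given $\mathcal R_j$, let $\mathcal S_j=\bigcup_{R\in\mathcal R_j}\mathcal S(R)$. For $j\leq k$, form $\mathcal R_{j+1}$ by taking in each $R\in\mathcal S_j$ the maximal proper subcubes that belong to $\mathcal C$ and have side at least $2^{-k-1}l(R)$. Set $\mathcal R_{k+2}=\emptyset$ and
\[
A_R=D(R)\setminus\bigcup_{R'\in\mathcal R_{j+1}}D(R'),\qquad R\in\mathcal S_j,\quad 1\leq j\leq k+1.
\]
These are disjoint subsets of $D$.

Let $u\in G'$. Among any $k+1$ cubes containing $\Phi(u)$, one is good. Hence $\Phi(u)$ lies in a cube of $\mathcal R_1$. If it lies in a cube of $\mathcal S_j$ with $j\leq k$, it also lies in a cube of $\mathcal R_{j+1}$. It cannot lie in a cube of $\mathcal S_{k+1}$. Consequently $G'\subset D\setminus\bigcup A_R$, and
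\begin{equation}\label{eq:gain}
\sum_R\mu(A_R)\leq\mu(D)-r^n/(2K).
\end{equation}

Let $s<2^{-k-1}/K$. If $l(R)=l$, then $\partial_{sl}A_R$ lies in $W_l$, and $\Phi$ maps it within $Ksl$ of the grid hyperplanes of mesh $2^{-k-1}l$. For fixed $l$ these sets have bounded overlap. Similarly, $\partial_{sr}D\subset3B$ is mapped within $Ksr$ of the grid of mesh $2^{-k-1}r$. By Fubini's theorem and \eqref{eq:carleson},
\begin{equation}\label{eq:thin}
\Ex\Big(\mu(\partial_{sr}D)+\sum_R\mu(\partial_{sl(R)}A_R)\Big)\leq C(K,\eta)sr^n.
\end{equation}
Fix $\xi$ for which the quantities in \eqref{eq:cuts} and \eqref{eq:thin} are at most three times these bounds.

Apply the admissibility of $\theta$ to each $A_R$, at the scale $\Lambda l(R)$ and with the parameter $s/\Lambda$. The cubes in each $\mathcal S_j$ are disjoint, so $\sum_Rl(R)^n\leq C(K)(k+1)r^n$. Now pass from generation $k+1$ back to generation $1$, using \eqref{eq:subadd} and \eqref{eq:tree} alternately. Every use of \eqref{eq:subadd} involves at most $C(K,k)$ sets, and every $e(R)$ occurs at most twice. By \eqref{eq:gain} we obtain $L$, independent of $B$ and $\pi$, with
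\[
\N(D,Lr)\leq\theta\mu(D)-\frac{\theta_0r^n}{2K}+C(K)\eta r^n+C(K,\eta,\theta)sr^n.
\]
Choosing first $\eta$ and then $s$ small gives \eqref{eq:claim} with $c=\theta_0/(4K)$.
\end{proof}

It remains to show that there are enough slices. For this we realize Poincar\'e duality by the cells of a random partition, of the kind used for Lipschitz extension in \cite{LN}. Let $Z$ be a maximal $\delta$--separated subset of $X$ with a fixed ordering. Write $d_z=d(\cdot,z)$, and choose independent radii $t_z$ uniformly in $(\delta,2\delta)$. For $\sigma=\{z_0<\dots<z_j\}\subset Z$ put
\begin{align*}
A_\sigma&=\{d_{z_j}<t_{z_j}\}\cap\{d_z>t_z\text{ for all }z<z_j,\ z\notin\sigma\},\\
S_\sigma&=\big\langle\cur X,(d_{z_0},\dots,d_{z_{j-1}}),(t_{z_0},\dots,t_{z_{j-1}})\big\rangle\res A_\sigma.
\end{align*}
Then $\Ex\,\M(S_\sigma)\leq C\delta^{n-j}$, and $S_\sigma=0$ unless $\diam\sigma\leq4\delta$. Let $P_\rho$ be the complex whose simplices are the subsets of $Z$ of diameter at most $\rho$. For an integer cochain $\alpha$ on $P_\rho$, where $\rho\geq4\delta$, write $S(\alpha)=\sum\alpha_\sigma S_\sigma$.

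\begin{lemma}\label{lem:duality}
Let $|f|\leq r$ with $r$ small, and let $r/\delta$ be a positive integer. There is an integer $q$--cochain $\alpha$, supported within distance $Cr$ of the image of $f$, such that $\sum|\alpha_\sigma|\leq C(r/\delta)$ and
\[
\Ex\Fill\big(\cur f-\partial S(\alpha)\big)\leq C\delta r^{m-1}.
\]
Here $C(r/\delta)$ denotes a constant depending on the ratio $r/\delta$.
\end{lemma}

\begin{proof}
First we show that $S$ is a chain map up to sign. Give the $t_z$ arbitrary smooth probability densities in $(\delta,2\delta)$, and let $u_z(x)$ be the probability that $t_z>d_z(x)$. The mean of $S_\sigma$ is then $(-1)^j\cur X\res\omega_\sigma$, where
\[
\omega_\sigma=u_{z_j}\prod_{z<z_j,\ z\notin\sigma}(1-u_z)\;du_{z_0}\wedge\dots\wedge du_{z_{j-1}}.
\]
At every point of $X$, some $u_z$ equals $1$, and the $z$ with $u_z>0$ span a simplex of $P_{4\delta}$. Radial projection identifies the set of all such vectors in $[0,1]^Z$ with $P_{4\delta}$. Thus $u=(u_z)$ maps $X$ into $P_{4\delta}$, and the $\omega_\sigma$ are piecewise smooth forms on $P_{4\delta}$.

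On each cubical cell some coordinate is identically $1$. Telescoping the products therefore gives
\[
\sum_z\omega_{\{z\}}=1,\qquad d\omega_\sigma=-\sum_\tau[\tau:\sigma]\,\omega_\tau,
\]
where $[\tau:\sigma]$ is the incidence number. The form $\omega_\sigma$ vanishes on simplices that do not contain $\sigma$, so Stokes' theorem gives $\int_\sigma\omega_\sigma=(-1)^j$. Hence $\sum\alpha_\sigma\omega_\sigma$ represents $(-1)^j\alpha$ when $\alpha$ is a $j$--cocycle. The densities were arbitrary, and the homotopy class of $u$ does not depend on them. We conclude that, almost surely, $\partial S(\alpha)=\pm S(d\alpha)$, and $S(\alpha)$ has total multiplicity $\pm\langle u^*\alpha,[X]\rangle$ for every $n$--cocycle $\alpha$. The signs depend only on the degree.

Next, there is $\Lambda$ such that the following hold for $x\in X$ and $4\Lambda\delta\leq\rho\leq t$, with $t$ small.
\begin{itemize}
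\item[(a)] Some $n$--cocycle $\alpha$ on $P_\rho$, supported in $B(x,\Lambda\rho)$, has $\langle u^*\alpha,[X]\rangle=1$.
\item[(b)] Let $\alpha$ be a $j$--cocycle on $P_\rho$ supported in $B(x,t)$, where $1\leq j\leq n$, and let $\langle u^*\alpha,[X]\rangle=0$ if $j=n$. Then $\alpha=d\beta$ on $P_{\rho/\Lambda}$ for some $\beta$ supported in $B(x,\Lambda t)$.
\end{itemize}
Indeed, take a skeleton of $P_\rho$ of bounded dimension, at least $n+1$, that contains $P_{4\delta}$. Extend the inclusion of $Z$ to a continuous mapping $g$ of this skeleton into $X$ with $\diam g(\sigma)\leq C\diam\sigma$. Then $gu$ is homotopic to the identity, so the pullback under $g$ of the generator of $H^n(X,X\setminus\{x\})$ gives (a). For (b), Poincar\'e duality identifies the mapping
\[
H^j_c(B(x,2t))\to H^j_c(B(x,Ct))
\]
with the mapping induced on $H_{n-j}$ by the inclusion. The inclusion is null--homotopic, so $u^*\alpha$ is sent to zero. Now pull back by $g$, and note that on the skeleton of $P_{\rho/\Lambda}$ the mapping $ug$ is linearly homotopic in $P_\rho$ to the inclusion.

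Divide $\partial Q$ into cubes of side $l(Q)\delta/r$, and regard $Q$ as a single $m$--cell. To each vertex $c$ assign the cocycle $\alpha_c$ from (a), with $x=f(c)$ and $\rho=4\Lambda^m\delta$. Using (b), assign inductively to each $j$--cell $c$ an $(n-j)$--cochain $\alpha_c$ on $P_{4\Lambda^{m-j}\delta}$ with $d\alpha_c=\alpha_{\partial c}$. For $c\subset\partial Q$ it is supported within $C\delta$ of $f(c)$. It solves an integer linear system of bounded size with bounded data, so we may take its coefficients to be bounded by $C$. In the same way, $\alpha_Q$ is supported within $Cr$ of the image of $f$, and the sum of the absolute values of its coefficients is at most $C(r/\delta)$.

With suitable signs, $c\mapsto\pm S(\alpha_c)$ is a chain map that sends vertices to $0$--currents of total multiplicity one. For the $j$--cells $c\subset\partial Q$, define $H_c$ inductively as the cone in $\ell^\infty$, with vertex in $f(c)$, over the cycle $f_\#\cur c\mp S(\alpha_c)-H_{\partial c}$. Then $\Ex\,\M(H_c)\leq C\delta^{j+1}$. The sum of $H_c$ over the at most $C\,(r/\delta)^{m-1}$ cells of dimension $m-1$ has boundary $\cur f\mp\partial S(\alpha_Q)$. Thus $\alpha=\pm\alpha_Q$ has the required properties.
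\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m\geq3$, and assume that $X$ is locally Lipschitz $(m-2)$--connected. By Theorem~\ref{thm:holes}, the induction step amounts to $(P_m)$. Let $f$ be a small sphere, and rescale so that $|f|=1$. It is enough to find a perforation with
\begin{equation}\label{eq:goal}
|F|\leq L(\eps)\qquad\text{and}\qquad w(F)\leq\eps.
\end{equation}
Indeed, $\sum|f_i|^m\leq L^m$. Applying Lemma~\ref{lem:hurewicz} to every hole, with $\eps L^{-m}$ in place of $\eps$, then gives $(P_m)$ with $C\eps$.

If $m>n$, then $\cur f=0$. This is because $X$ carries no nonzero integral currents of dimension greater than $n$, and its integral $n$--cycles are multiples of $\cur X$, which has full support. Thus \eqref{eq:goal} holds with $f$ as the only hole.

Let $m\leq n$. Take $\alpha$ from Lemma~\ref{lem:duality}, with $\sum|\alpha_\sigma|\leq k=k(\delta)$. Each $S_\sigma$ in $S(\alpha)$ has the form $T^\sigma_y\res A_\sigma$, where $T_y^\sigma$ is a slice by a fixed $n$--Lipschitz mapping into $\R^q$. The point $y$ is random with density at most $\delta^{-q}$, and $A_\sigma$ is independent of $y$. All the sets $A_\sigma$ lie in a fixed ball $B$ of radius $C$.

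Let $\gamma,\theta,s>0$ be small. Cover $B$ by at most $C\gamma^{-n}$ disjoint Borel sets $A_i\subset2B$ of diameter at most $\gamma$, with $\sum_i\mu(\partial_{s\gamma}A_i)\leq Cs$. Successive differences of balls with suitably chosen radii will do, by averaging over the radii. These sets are not random. For each $\sigma$, Lemma~\ref{lem:slices} gives
\[
\sum_i\N(A_i,L\gamma)\leq C(\theta+C_\theta s+s).
\]
Let $S'_\sigma$ be the sum of the currents $T^\sigma_y\res A_i$ with $A_i\subset A_\sigma$. The probability that $A_i$ meets both $A_\sigma$ and its complement is at most $C\gamma/\delta$. Hence $\Ex\,\M(S_\sigma-S'_\sigma)\leq C\delta^{-q-1}\gamma$. Passing to measurable majorants, we find radii for which
\begin{multline*}
\Fill\Big(\cur f-\sum_\sigma\alpha_\sigma\partial S'_\sigma\Big)+\sum_\sigma|\alpha_\sigma|\sum_iv^\sigma_y(A_i,L\gamma)\\
\leq C\delta+Ck\delta^{-q}(\gamma/\delta+\theta+C_\theta s+s).
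\end{multline*}
Choose first $\delta$, then $\gamma$ and $\theta$, and finally $s$, so that the right--hand side is less than $\eps/2$.

For each pair with $A_i\subset A_\sigma$, take $|\alpha_\sigma|$ copies of an almost optimal competitor for $v_y^\sigma(A_i,L\gamma)$, reflected if $\alpha_\sigma<0$. Their number, their sizes and their distances from $f$ are bounded in terms of $\eps$. Inserting them into $f$ by Lemma~\ref{lem:sum} gives \eqref{eq:goal}. This completes the induction.

The retraction is now constructed as in \cite{LS}. Use the functions \eqref{eq:bumps} with $\rho=\dist(\cdot,X)$ and all $j\in\mathbb Z$, on the set $\{0<\rho<r_0\}$. Their nerve has bounded dimension, so for small $r_0$ the mapping $\psi$ extends to all of its simplices. The composition $\psi\circ\kappa$ is locally $C$--Lipschitz and moves $x$ by at most $C\rho(x)$. Extended by the identity on $X$, it is a Lipschitz retraction of $\{\rho<r_0/2\}$ onto $X$.
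\end{proof}

\section{Characterizations of absolute Lipschitz neighborhood retracts}

In this section we prove the result on removing holes that was used above, and we compare five conditions on a Semmes manifold $X$. Area means the parametrized Hausdorff area, as in \cite{LWY}.

\begin{enumerate}
\item\label{c:alnr} $X$ is an absolute Lipschitz neighborhood retract.
\item\label{c:all} $X$ is locally Lipschitz $k$--connected for every $k$.
\item\label{c:one} $X$ is locally Lipschitz $1$--connected.
\item\label{c:iso} Every Lipschitz loop of small length $l$ is the trace of a $W^{1,2}$--disc of area at most $Cl^2$.
\item\label{c:sob} The conclusion of Theorem~\ref{thm:weights} holds in $X$.
\end{enumerate}
We shall see that
\[
\eqref{c:alnr}\Rightarrow\eqref{c:all}\Rightarrow\eqref{c:one}\Rightarrow\eqref{c:iso}\Rightarrow\eqref{c:sob}\Rightarrow\eqref{c:one}\Rightarrow\eqref{c:alnr}.
\]
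For the first implication, extend into $\ell^\infty$ and retract. The second is trivial, the third follows by parametrizing the loop by arc length, and the last is Theorem~\ref{thm:main}. The following example, which is not used in the proofs, shows that the conditions can fail.

\begin{example}
Semmes \cite{Se96b} puts a self--similar metric on the decomposition space of the Bing double. At stage $k$ there are $2^k$ solid tori of diameter comparable to $\lambda^k$. For $2\lambda^3<1$ the result is a Semmes manifold homeomorphic to $S^3$; see \cite{PW}. By Freedman and Skora \cite{FS}, a disc spanning a meridian of the first torus has at least $2^k$ essential pieces in the tori of stage $k$. Each piece has area at least $\lambda^{2k}/C$. If $2\lambda^2>1$, the meridian therefore bounds no Lipschitz disc. Since the space is simply connected, \eqref{c:one} fails.
\end{example}

\begin{lemma}
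\eqref{c:iso} $\Rightarrow$ \eqref{c:sob} $\Rightarrow$ $(P_2)$.
\end{lemma}

\begin{proof}
We use the following result of \cite[Section 3]{LWY}. If a complete length space satisfies \eqref{c:iso} for loops of all lengths, then there is $p>2$ such that every $\lambda$--Lipschitz loop is the trace of a $W^{1,p}$--disc with $\|g\|_p\leq C\lambda$.

Consider the complete quasiconvex space
\[
Y=(X\times[0,1])\cup(\ell^\infty\times\{1\}).
\]
A short loop of length $l$ that misses the top level can be moved vertically into one level and filled there by \eqref{c:iso}. Every other loop is within vertical distance $Cl$ of the top level, where it can be filled by a cone. The vertical homotopies have area at most $Cl^2$. Thus the quoted result applies to $Y$ with its length metric. By Morrey's inequality, the disc obtained for a small loop in $X\times\{0\}$ stays in $X\times[0,1)$. Projecting it to $X$ proves \eqref{c:sob}.

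Now assume \eqref{c:sob}, and rescale so that $\Lip f=1$. For $\lambda\geq1$, let $U$ be the subset of $\inte Q$ where the maximal function of $g^p\chi_Q$ exceeds $\lambda^p$. Then $|U|\leq C\lambda^{-p}$, and $u$ is $C\lambda$--Lipschitz on $Q\setminus U$ by Morrey's inequality. By quasiconvexity, $u|_{Q\setminus U}$ has a $C\lambda$--Lipschitz extension to the boundaries of the Whitney squares of $U$. This is a perforation with $\sum|f_i|^2\leq C\lambda^{2-p}$, and $(P_2)$ follows.
\end{proof}

The remaining implication is the case $m=2$ of the next theorem. Its proof uses only the completeness of $X$.

\begin{theorem}\label{thm:holes}
Let $m\geq2$. If $(P_m)$ holds, then every sphere $f:\partial Q\to X$ with $|f|$ small has a $C\Lip f$--Lipschitz extension to $Q$.
\end{theorem}

A direct iteration of $(P_m)$ multiplies the Lipschitz constant by $L$ at each step. To prevent this, we enlarge the holes in the domain by solving a prescribed Jacobian inequality. In the plane such inequalities were solved by Fischer and Kneuss \cite{FK}, building on \cite{ACP}. G\'asp\'ar \cite{Ga} has solved the closely related problem of Laczkovich in all dimensions. We give a proof of the form we need, based on a duality argument of Uy \cite{Uy}. Let $B$ be the closed unit ball of $\R^m$.

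\begin{lemma}\label{lem:jacobian}
There is $c_m>0$ with the following property. If $0\leq b\leq N\chi_B$ and $\int b\leq c_m$, then there is a homeomorphism $H$ with Jacobian $J_H\geq b$ almost everywhere. It is a composition of at most $k_1(N,m)$ mappings $\mathrm{id}+v_j$, where $v_j$ is supported in $B$ and $\Lip v_j\leq1/4$.
\end{lemma}

\begin{proof}
Let $E\subset B$ with $|E|\leq|\frac12B|/2$. We first find a $C$--Lipschitz field $v$, supported in $B$, with $\operatorname{div}v=1$ on $E$. Put $G=\frac12B\setminus E$. Let $\mathcal K$ be the gradient of the fundamental solution of the Laplacian, and let $Th=D(\mathcal K*h)$.

There is $h$ with $0\leq h\leq\chi_G$, $\int h\geq|G|/2$ and $\|Th\|_\infty\leq C$. Indeed, the images under $T$ of the functions satisfying the first two conditions form a weakly compact convex subset of $L^2$. If the third always failed, separation would give $g\in L^1\cap L^2$ with $\int hT^*g>C\|g\|_1$ for all these $h$. But $T^*$ is of weak type $(1,1)$, so $|T^*g|\leq C\|g\|_1/|G|$ on at least half of $G$ when $C$ is large. The characteristic function of that set gives a contradiction.

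Let $\varphi$ be a smooth radial function supported in $\frac14B$ with integral one. Put $a=|B|/\int h$ and
\[
v=\mathcal K*(\chi_B-|B|\varphi)-a\,\mathcal K*(h-h*\varphi)+a\int\!\!\int_0^1x\,\varphi(\cdot-tx)\,h(x)\,dt\,dx.
\]
Each term is $C$--Lipschitz and supported in $B$, the first two by Newton's theorem. Moreover, $\operatorname{div}v=\chi_B-ah$, which equals $1$ on $E$.

For a small $\tau=\tau(m)$, the field $\tau v$ is $1/4$--Lipschitz, and $\mathrm{id}+\tau v$ has Jacobian at least $1/2$ almost everywhere and at least $1+\tau/2$ on $E$. Put $a_j=(1+\tau/2)^j/N$ and $H_0=\mathrm{id}$. Suppose that $J_{H_j}\geq a_jb$ and $a_j<1$. The set $E=H_j(\{J_{H_j}<4a_jb\})\subset B$ has measure at most $4c_m$. With the corresponding $v$, the mapping $H_{j+1}=(\mathrm{id}+\tau v)\circ H_j$ has Jacobian at least $a_{j+1}b$. We stop when $a_j\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
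We start with a subdivision procedure. There is $C_1$ such that, for every $0<\beta<1$, each small sphere has a perforation with at most $k(\beta)$ holes and
\begin{equation}\label{eq:subdivide}
|F|\leq C(\beta)|f|,\qquad|f_j|\leq\beta|f|,\qquad\sum_j|f_j|^m\leq C_1|f|^m.
\end{equation}
The cubes can be taken disjoint, interior to $Q$, and dyadic of generation at most $C(\beta)$.

To see this, apply $(P_m)$ with $\eps=1/2$ and make the holes dyadic, so that $|F|\leq L_0|f|$. Fix a dyadic number $t\leq\beta/L_0$. Keep the holes of side at least $tl(Q)$, and declare all dyadic cubes of side $tl(Q)$ outside them to be holes. The boundaries of these cubes lie in the domain of $F$. The new holes have size at most $\beta|f|$ and contribute at most $L_0^m|f|^m$ to the sum. Repeat the procedure inside the kept holes, $j$ times in all, where $2^{-j/m}\leq\beta$. Finally add collars. This gives \eqref{eq:subdivide} with $C_1=2L_0^m+1$.

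Now rescale so that $Q=[-1,1]^m$ and $\Lip f\leq1$. We shall construct a perforation with Lipschitz constant at most $C$, all of whose holes are $1$--Lipschitz on cubes of side at most $l(Q)/2$. This proves the theorem. Indeed, we can repeat the construction in every hole indefinitely without increasing the Lipschitz constant. The result is defined on a dense subset of $Q$, and it extends by completeness.

By $(P_m)$ and a radial collar, $f$ has a perforation with cubes $Q_i\subset B$ such that the numbers $s_i=|f_i|+\eps^{1/m}l(Q_i)$ satisfy
\[
\sum_is_i^m\leq C\eps,\qquad\eps^{1/m}\leq s_i/l(Q_i)\leq L(\eps).
\]
Let $b=C_2\sum_i(s_i/l(Q_i))^m\chi_{Q_i}$, where $C_2$ is large in terms of $C_1$ and $m$. Fix $\eps$ so that $\int b\leq c_m$, and take $H$ and $k_1$ from Lemma~\ref{lem:jacobian}. Then $H$ is $2^{k_1}$--bi--Lipschitz, fixes $\partial Q$, and satisfies $|H(\frac12Q_i)|\geq2^{-m}C_2s_i^m$. Fix a dyadic number $a\leq2^{-k_1}/(8\sqrt m)$, and let $\beta=a/(8L(\eps))$.

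Consider one cube $Q_i$, normalized to have side $1$ and center $0$. Insert into it the perforation \eqref{eq:subdivide} of $f_i$, with holes $f_{ij}$ on cubes $Q_{ij}$. Let $s_{ij}$ be the least power of two that is at least $|f_{ij}|+\beta s_i/k(\beta)$. Then
\[
2s_{ij}\leq a,\qquad\sum_j(2s_{ij})^m\leq2^{-m}C_2s_i^m.
\]
Take the grid of mesh $a$ that has a cube centered at $H(0)$, and let $U$ be the interior of the union of its closed cubes that meet $H(\frac12Q_i)$. This is a connected open subset of $H(Q_i)$ of measure at least $2^{-m}C_2s_i^m$. Placing dyadic cubes in decreasing order of size, we find cubes $S_{ij}$ of side $s_{ij}$ whose doubles have disjoint interiors in $U$.

Next we make $H$ a translation near $0$. Let $x_{j-1}$ be the image of $0$ under the first $j-1$ factors of $H$, and put $t=2^{-k_1}/8$. Replace $v_j$ by $v_j\circ p_j$, where $p_j$ is $2$--Lipschitz, collapses $B(x_{j-1},t)$ to its center, and is the identity outside $B(x_{j-1},2t)$. The new composition $\tilde H$ is $2^{k_1}$--bi--Lipschitz. It equals $H$ outside $B(0,1/4)$, and it translates $aQ_i$ onto the grid cube centered at $H(0)$.

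Since $m\geq2$ and $U$ is connected, there is a diffeomorphism $\Phi$, compactly supported in $U$, that maps each $S_{ij}$ homothetically onto $\tilde H(aQ_{ij})$. Here $aQ_{ij}$ is the dilate about $0$. One obtains $\Phi$ by shrinking the cubes, sliding them along arcs, and expanding them. Similarly, there is a diffeomorphism $\Psi$, supported in $Q_i$, that maps each $aQ_{ij}$ homothetically onto $Q_{ij}$. Up to translation, only finitely many configurations can occur. Hence $\Lip\Phi$ and $\Lip\Psi$ may be bounded independently of $f$ and $i$.

The mapping $\Psi\circ\tilde H^{-1}\circ\Phi$ sends $H(Q_i)$ onto $Q_i$, agrees with $H^{-1}$ on the boundary, and maps $S_{ij}$ homothetically onto $Q_{ij}$. Replacing $H^{-1}$ by these mappings on all the sets $H(Q_i)$, we obtain a $C$--Lipschitz homeomorphism of $Q$ that fixes $\partial Q$. We precompose the subdivided perforation with it. The hole $f_{ij}$ now lies on a cube of side $s_{ij}\geq|f_{ij}|$, so it is $1$--Lipschitz, as required.
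\end{proof}

We have now proved all the implications.

\begin{corollary}\label{cor:equiv}
For a Semmes manifold $X$, the conditions \eqref{c:alnr}--\eqref{c:sob} are equivalent. If they hold, every continuous mapping from a compact metric space into $X$ is a uniform limit of Lipschitz mappings. Moreover, there is a surjective Lipschitz homotopy equivalence $\varphi:M\to X$ with $\varphi_\#\cur M=\cur X$.
\end{corollary}

\begin{proof}
Approximate the continuous mapping by Lipschitz mappings into $\ell^\infty$ and retract. Applied to an orientation preserving homeomorphism $M\to X$, this gives $\varphi$. It has degree one, so it is surjective. Let $\psi:X\to M$ be a Lipschitz approximation of the inverse homeomorphism. Both compositions are close to the identity, and hence Lipschitz homotopic to it. Finally, $\varphi_\#\cur M$ is a multiple of $\cur X$, and applying $\psi_\#$ shows that the factor is one.
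\end{proof}

If an Ahlfors $n$--regular space is quasisymmetric to $M$, the pullback of its Hausdorff measure is given by a strong $A_\infty$--weight \cite[Theorem 7.11]{HK}. By Bonk and Kleiner \cite{BK}, this applies to every Semmes manifold homeomorphic to $S^2$. Theorem~\ref{thm:weights} and Corollary~\ref{cor:equiv} therefore give the following.

\begin{corollary}
Every deformation of $M$ by a strong $A_\infty$--weight is an absolute Lipschitz neighborhood retract and is Lipschitz homotopy equivalent to $M$. The same holds for every Ahlfors $n$--regular space quasisymmetric to $M$, and in particular for every Ahlfors $2$--regular, linearly locally contractible $2$--sphere.
\end{corollary}

\end{document}
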